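\documentclass[11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\providecommand{\C}{}\renewcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\D}{\mathbb D}
\renewcommand{\P}{\mathbb P}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}\newcommand{\cG}{\mathcal G}\newcommand{\cN}{\mathcal N}
\newcommand{\fa}{\mathfrak a}\newcommand{\fh}{\mathfrak h}
\newcommand{\oF}{\overline F}
\newcommand{\ty}[1]{\mathsf{#1}}
\DeclareMathOperator{\lct}{lct}\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Hom}{Hom}

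\title[Wall crossing for surface pairs and K3 surfaces]{Wall crossing for stable surface pairs and for K3 surfaces with a nonsymplectic automorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Consider K3 surfaces $X$ with a purely nonsymplectic automorphism of order $N$ that fixes a curve $R$ of genus $\ge2$. For small $c$, the KSBA compactification of the pairs $(X,cR)$ is known to be semi-toroidal. We describe it Hodge-theoretically for every $N$ and every $0<c\le 1$: it is a wonderful blow-up of the semi-toroidal compactification along Shimura subvarieties attached to root systems. More generally, for stable surface pairs with smooth general member and coefficient $>1/2$, we identify the wall-crossing morphisms with pull-backs of wonderful models of Coxeter arrangements.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

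\section{Introduction}

\subsection*{Background}
A KSBA compactification depends on the weight given to the divisor. For K3 surfaces, it has been matched with Hodge theory when this weight is very small \cite{AE23,AEH}. Here we treat all weights, for K3 surfaces polarized by the fixed curve of an automorphism.

Let $\sigma$ be an automorphism of order $N\ge2$ of a smooth K3 surface that multiplies the $2$-form by $\zeta=\exp(2\pi i/N)$. A marking turns $\sigma^*$ into an isometry $\rho$ of the K3 lattice $L$. The periods lie in a connected domain $\D$ in the projectivized $\zeta$-eigenspace of $\rho$. It is of type IV if $N=2$, and it is a ball otherwise. The moduli space is open in $\D/\Gamma_\rho$, where $\Gamma_\rho$ is the stabilizer of $\D$ in the centralizer of $\rho$. We always assume that
\begin{equation}\tag{$\exists g\ge2$}\label{eq:g2}
\sigma \text{ fixes pointwise a curve } R \text{ of genus } g\ge 2 .
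\end{equation}
Contracting the curves disjoint from $R$ gives a K3 surface $X$ with Du Val singularities on which $R$ is ample. So $(X,cR)$ is a stable pair for every rational $0<c\le1$. Let $\oF_\rho(c)$ be the normalization of the resulting KSBA compactification.

Alexeev, Engel, and Han proved that $\oF_\rho(\epsilon)$ is semi-toroidal for $0<\epsilon\ll1$ \cite[Theorem 3.26]{AEH}. Its semifan is computed in \cite{AET,AE22} for $N=2$. Alexeev, Deopurkar, and Han \cite{ADH} computed it for the maximal families with $N=3$ and for one family with $N=4$. At the other extreme, $\oF_\rho(1)$ maps to the Deligne--Mumford space $\overline M_g$. The general theory \cite{ABIP,MZ} connects the two extremes by finitely many wall-crossing morphisms, but it does not say what these morphisms are.

\subsection*{Results}
For $x\in\D$, let $\Phi_x$ be the finite root system formed by the roots of $L$ orthogonal to $x$ and to the class $[R]$. Call a root system $\Phi\subset L$ \emph{special} if it is an irreducible component of some $\Phi_x$, it is $\rho$-invariant, and
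\[ \tr(\rho\mid \Z\Phi)\le -2 .\]
Let $r(\Phi)$ be the dimension of the $\zeta$-eigenspace of $\rho$ on $\C\Phi$. We show that every special $\Phi$ occurs in Table~\ref{tab:walls}, which assigns to it a number $c(\Phi)$.

\begin{table}[ht]
\begin{tabular}{cllll}
\toprule
$N$ & $\Phi$ & $r(\Phi)$ & $c(\Phi)$ & type of $(X,R)/\sigma$\\
\midrule
$2$ & $A_k$, $k\ge2$ & $k$ & $2/(k+1)$ & $\ty A_k$\\
 & $D_k$, $k\ge4$ & $k$ & $1/(k-1)$ & $\ty D_k$\\
 & $E_6,\,E_7,\,E_8$ & $6,\,7,\,8$ & $1/6,\ 1/9,\ 1/15$ & $\ty E_6,\,\ty E_7,\,\ty E_8$\\
 & $D_{k+1}$, $k\ge3$ & $k$ & $1/(k-1)$ & $\ty C_k$\\
 & $E_6$ & $4$ & $1/3$ & $\ty F_4$\\ \addlinespace
$3$ & $D_4,\,E_6,\,E_8$ & $2,\,3,\,4$ & $1/2,\ 1/4,\ 1/10$ & $\ty A_2,\,\ty A_3,\,\ty A_4$\\
 & $E_7$ & $3$ & $1/4$ & $\ty C_3$\\ \addlinespace
$4$ & $E_6$ & $2$ & $1/3$ & $\ty A_2$\\
$5$ & $E_8$ & $2$ & $1/6$ & $\ty A_2$\\
\bottomrule\\
\end{tabular}
\caption{Special root systems and their walls. The last column refers to Table~\ref{tab:types}.}\label{tab:walls}
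\end{table}

To avoid weighted blow-ups, we add a level structure. Let $T_\rho\subset L$ be the sublattice on which the eigenvalues of $\rho$ are primitive $N$-th roots of unity. Fix $n\ge3$, and let $\Gamma\subset\Gamma_\rho$ be the normal subgroup acting trivially on $T_\rho^\perp$ and on $L/nL$. Let $\oF_\Gamma(c)$ be the normalization of $\oF_\rho(c)$ in $\D/\Gamma$, so that $\oF_\rho(c)$ is its quotient by a finite group. Write $\oF_\Gamma=\oF_\Gamma(\epsilon)$. For special $\Phi$, let $Z_\Phi\subset\oF_\Gamma$ be the closure of the image of $\D\cap\Phi^\perp$. It has codimension $r(\Phi)$.

\begin{theorem}\label{thm:k3}
For every $\rho$ satisfying \eqref{eq:g2} and every $0<c\le1$, the space $\oF_\Gamma(c)$ is the blow-up of the semi-toroidal compactification $\oF_\Gamma$ in the product of the ideals of the $Z_\Phi$, where $\Phi$ runs over the $\Gamma$-orbits of special root systems with $c(\Phi)<c$.

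Near every point of $\oF_\Gamma$, including the boundary points, this blow-up is the product of an identity map and a De Concini--Procesi wonderful model of an arrangement of linear subspaces.
\end{theorem}

\begin{corollary}\label{cor:walls}
The values of $c$ at which $\oF_\rho(c)$ changes are exactly the numbers $c(\Phi)$ for special $\Phi$. Blowing up all the $Z_\Phi$ resolves the rational map $\oF_\Gamma\dashrightarrow\overline M_g$ given by the fixed curve.
\end{corollary}

For example, K3 surfaces of degree $2$ have exactly $26$ walls. There are at most three walls if $N=3$, and at most one if $N\ge4$.

The birational geometry behind Theorem~\ref{thm:k3} is not special to K3 surfaces. It gives a two-dimensional analogue of Hassett's description of the reduction morphisms for weighted pointed curves \cite{Has03}.

\begin{theorem}\label{thm:general}
Let $1/2<a<w\le1$. Let $(\cY,a\cB)\to S$ be a stable family of surface pairs over a normal variety, with $\cB$ $\Q$-Cartier. Assume that the general fiber is a smooth surface $Y$ with an at worst nodal curve $B$, and that $K_Y+B$ is ample. Let $S_w\to S$ be the normalized graph of the rational map from $S$ to the KSBA moduli space of weight $w$. Fix $s\in S$, and let $q_1,\dots,q_m$ be the points at which $(Y_s,B_s)$ is not slc.
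\begin{enumerate}
\item Each $q_i$ is a simple boundary singularity of type $\ty A_k$, $\ty D_k$, $\ty E_k$, $\ty C_k$, or $\ty F_4$, or it is the quotient of $\ty C_{2k}$ by $\pm1$. Let $V_i=\fa_i/W_i$ be the deformation space of this type, where $W_i$ is its Weyl group.
\item Over a neighborhood of $s$, the morphism $S_w\to S$ is the normalized strict transform of $\prod V_{i,w}\to\prod V_i$ under the classifying map $S\to\prod V_i$. Here $V_{i,w}$ is the quotient by $W_i$ of the wonderful blow-up of $\fa_i$ along the flats of the singularities with log canonical threshold $<w$ (Definition~\ref{def:wonderful}).
\end{enumerate}
\end{theorem}

If $S$ is a finite cover of a moduli space of weight $a$, this describes the reduction morphism from weight $w$ to weight $a$. The $\Q$-Cartier hypothesis then costs nothing. By \cite{ABIP}, it holds after lowering $a$ slightly, and doing so does not change the normalized moduli space.

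All our results concern normalizations. The semifan of $\oF_\Gamma$ is an input to Theorem~\ref{thm:k3}, and we do not compute it.

\subsection*{Strategy of the proof}
Call a point of $(Y,B)$ \emph{bad} if the pair is not slc there. We raise the weight in a one-parameter degeneration. When the weight passes the threshold of a bad point, a weighted blow-up replaces the point by a new component, the \emph{tail}. The moduli of the tail are the limiting ratios of the periods of the vanishing cycles. The stable model also undergoes flips, which are global in nature. We show that they never touch a bad point, and that they involve only countably many choices. So they do not affect the normalized moduli space.

For K3 surfaces we apply this to $X/\sigma$, whose branch curve has weight $1-(1-c)/N>1/2$. The Lefschetz formula detects the bad points in the lattice. Finally, the Eichler transvections attached to the vanishing cycles give vector fields on $\oF_\Gamma$. They show that the periods of these cycles split off a smooth factor, even at the boundary.

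\subsection*{About the blow-ups}
The construction of the tails goes back to Pinkham \cite{Pin} and Hassett \cite{Has00}. Casalaina-Martin and Laza \cite{CML} proved that the full wonderful blow-up of the Weyl cover resolves the map to $\overline M_g$ from the deformation space of a curve with $ADE$ singularities. Fedorchuk \cite{Fed} constructed the intermediate models for curves in types $A$ and $D$, and observed that they change at the log canonical thresholds. These papers study moduli of curves. Theorem~\ref{thm:general} says that such blow-ups are exactly the wall crossings for surface pairs, once the types $\ty C$ and $\ty F$ are added. For plane quartics, the spaces at both ends were determined by Hassett \cite{Has99} and Hacking \cite{Hac}.

\subsection*{Organization}
Section~\ref{sec:local} sets up the local models and their wonderful blow-ups. Section~\ref{sec:bad} classifies the bad points. Section~\ref{sec:arcs} studies one-parameter degenerations and proves Theorem~\ref{thm:general}. Section~\ref{sec:k3} proves Theorem~\ref{thm:k3} and Corollary~\ref{cor:walls}, and Section~\ref{sec:ex} has examples.

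\subsection*{Conventions}
The ground field is $\C$, weights are rational, and germs are analytic. We use stable families and their projective coarse moduli spaces as in \cite{Kol23}. In particular, a family $(\cY,w\cB)$ over a smooth curve is stable if $K_\cY+w\cB$ is relatively ample and $(\cY,w\cB+Y_t)$ is slc for all $t$. Stable limits are unique, and they do not change under base change. Log discrepancies are normalized so that lc means $\ge0$.

\section{Simple boundary singularities}\label{sec:local}

\subsection{The local models}
Consider a germ $Y=\{f(x,y,u)=0\}\subset\C^3$ with the divisor $B=\{u=0\}$. For $N\ge2$, it has the cyclic cover
\[ X=\{f(x,y,z^N)=0\},\qquad \sigma(x,y,z)=(x,y,\zeta z).\]
Table~\ref{tab:types} lists Arnold's simple boundary singularities \cite{Arn}.

\begin{table}[ht]
\begin{tabular}{lllll}
\toprule
type & $f$ & $Y$ & $B$ & $\ell$\\
\midrule
$\ty A_k,\ty D_k,\ty E_k$ & $u+g(x,y)$, $g$ of this type & smooth & $A_k,D_k,E_k$ & Coxeter number\\
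$\ty B_k$, $k\ge2$ & $xy+u^k$ & $A_{k-1}$ & $A_1$ & $2$\\
$\ty C_k$, $k\ge3$ & $x^2+yu+y^k$ & $A_1$ & $A_{k-1}$ & $2k-2$\\
$\ty F_4$ & $x^2+y^3+u^2$ & $A_2$ & $A_2$ & $6$\\
\bottomrule\\
\end{tabular}
\caption{The simple boundary singularities.}\label{tab:types}
\end{table}

Each $f$ is weighted homogeneous. If the weights satisfy $\wt x+\wt y+\frac12\wt u-\wt f=1$, then $\wt u=\ell$. The weighted blow-up is an orbifold log resolution, and its exceptional curve has log discrepancy $1+\ell/2-w\ell$ for $(Y,wB)$. Hence
\[ \lct(Y,B)=\frac12+\frac1\ell .\]
So the germ is bad exactly when $\ell\ge3$, that is, when $B$ has Milnor number $\mu(B)\ge2$.

\begin{lemma}\label{lem:arnold}
Suppose that $X$ is singular and Du Val. Then $(Y,B)$ is in Table~\ref{tab:types}. If it is bad, then $N$, its type, and the root system $\Phi$ of $X$ form an entry of Table~\ref{tab:walls}, and $\lct(Y,B)=1-(1-c(\Phi))/N$.
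\end{lemma}
\begin{proof}
The Gorenstein germ $X$ is Du Val if and only if $(Y,(1-\frac1N)B)$ is klt. So for the first statement we may take $N=2$. This case is due to Arnold, and we recall the argument.

If $Y$ is smooth, we get the first row. Otherwise, the quadratic part of $f(x,y,z^2)$ is that of $f(x,y,0)$, and it is nonzero. If it has rank $2$, the Morse lemma with parameters gives $\ty B_k$. If it has rank $1$, we may write $f=x^2+g(y,u)$. The cubic part $\beta y^3+\gamma yz^2$ of $g(y,z^2)$ is nonzero. If $\gamma\ne0$, then $\{g=0\}$ is a node with one branch tangent to $\{u=0\}$. This gives $\ty C_k$. If $\gamma=0$, then $u^2$ occurs in $g$, because $g(y,z^2)\notin(y,z^2)^3$. So $g$ is $y^3+u^2$ plus terms of higher weight. These can be removed, as $\C[y,u]/(y^2,u^2)$ has no elements of higher weight. This gives $\ty F_4$.

For general $N$, the klt condition reads $1/N+1/\ell>1/2$. Its solutions with $\ell\ge3$ are those in Table~\ref{tab:walls}, and $\Phi$ is read off from $f(x,y,z^N)$.
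\end{proof}

\subsection{Deformations and periods}\label{subsec:periods}
Fix a type and an $N$ for which $X$ is Du Val; the value $N=2$ is always allowed. Let $\omega_0$ be the residue $2$-form on $X$ and on its deformations. Rescale the weights so that $\omega_0$ has weight $1$. Put $\fh=\Hom(\Z\Phi,\C)$, and for $v\in\fh$ put $\Phi_v=\{\alpha\in\Phi:\alpha(v)=0\}$.

We use the following facts \cite{Bri,Loo,Slo}. The base of the weighted homogeneous miniversal deformation of $X$ is $\fh/W(\Phi)$, compatibly with the weights. The family of affine surfaces $X_v$, $v\in\fh$, has a simultaneous resolution, whose fibers are simply connected and have $H_2=\Z\Phi$. The periods are $\int_\alpha\omega_0=\alpha(v)$. The singular points of $X_v$ correspond to the irreducible components of $\Phi_v$, which are their systems of vanishing roots.

Let $m_1,\dots,m_r$ be a monomial basis of $\C[x,y,u]/(f_x,f_y,uf_u)$. The number $r$ is the subscript of the type. The miniversal deformation of $(Y,B)$ is
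\begin{equation}\label{eq:model}
f+\textstyle\sum\lambda_im_i=0,\qquad (\lambda_i)\in V=\C^r,
\end{equation}
with the divisor $u=0$. Substituting $u=z^N$ identifies $V$ with the $\sigma$-fixed part of $\fh/W(\Phi)$.

The general fiber over $V$ is smooth. Mark one such fiber, so that $\sigma$ acts on $\Phi$ and on $\fh$. Its $H^2$ has the basis $m\omega_0$, where $m$ runs through a monomial basis of the Jacobian ring of $X$. So the $\zeta$-eigenspace $\fa\subset\fh$ has dimension $r$. It contains the periods of the nearby fibers over $V$, and hence it is an irreducible component of the preimage of $V$. Thus $V=\fa/W$, where $W$ is the group induced on $\fa$ by its stabilizer in $W(\Phi)$. For $N=2$, this is the Weyl group that gives the type its name. We write $(Y_v,B_v)$ for the fiber of \eqref{eq:model} over $v\in\fa$.

The fixed locus of $\sigma$ on the smooth fiber is the Milnor fiber of $B$. So the Lefschetz formula gives
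\begin{equation}\label{eq:trace}
\tr(\sigma\mid\Z\Phi)=-\mu(B).
\end{equation}

\begin{lemma}\label{lem:unit}
Let $\cX\to(S,s)$ be the deformation of the germ $X$ induced by $v\colon(S,s)\to(\fh,0)$. Let $\omega$ be any generator of $\omega_{\cX/S}$. Then $\int_\alpha\omega=u_\alpha\cdot\alpha(v)$ for $\alpha\in\Phi$, where $u_\alpha$ is holomorphic on $S$, and $u_\alpha(s)$ is nonzero and independent of $\alpha$.
\end{lemma}
\begin{proof}
Write $\omega=g\omega_0$, where $g$ is a unit on $\C^3\times S$. Regard $v$ as an independent variable. Then $I_\alpha=\int_\alpha g\omega_0$ is holomorphic near $(0,s)\in\fh\times S$. It vanishes when $\alpha(v)=0$, because $\alpha$ is then a combination of exceptional curves. So $I_\alpha=u_\alpha\cdot\alpha(v)$. By homogeneity, $I_\alpha(tv,s)/t$ tends to $g(0,s)\alpha(v)$ as $t\to0$. Hence $u_\alpha(0,s)=g(0,s)$.
\end{proof}

\subsection{Wonderful blow-ups}\label{subsec:wonderful}
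Call $\Psi\subset\Phi$ a \emph{bad subsystem} if it is a $\sigma$-invariant component of $\Phi_v$ for some $v\in\fa$ and $\tr(\sigma\mid\Z\Psi)\le-2$. A singular point of $X_v$ lies on $\{z=0\}$ if and only if its root system is $\sigma$-invariant. So, by Lemma~\ref{lem:arnold} and \eqref{eq:trace}, the bad points of $(Y_v,B_v)$ correspond to the bad components of $\Phi_v$. By Table~\ref{tab:walls}, the type of such a point depends only on $\Psi$ with its $\sigma$-action. We write $\lct(\Psi)$ for its threshold and $\fa_\Psi$ for the space $\fa$ of its model.

The restriction $\fa\to\fa_\Psi$ is surjective. Consequently, the bad subsystems for the model of $\Psi$ are the bad subsystems of $\Phi$ contained in $\Psi$.

\begin{lemma}\label{lem:monotone}
Let $\Psi$ be bad, let $v\in\fa$ vanish on $\Psi$, and let $\Psi'$ be the component of $\Phi_v$ containing $\Psi$. Then $\Psi'$ is bad. If $\Psi'\ne\Psi$, then $\lct(\Psi')<\lct(\Psi)$.
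\end{lemma}
\begin{proof}
For general $v'\in\fa\cap\Psi^\perp$, the system $\Psi$ is a component of $\Phi_{v'}$. As $v'\to v$, its point tends to the point of $\Psi'$, which is therefore bad. Now compare the singularities of $Y$ and $B$ in Table~\ref{tab:types}. A type in the first row deforms only to its subdiagrams, and the proper ones have smaller Coxeter numbers. The other bad types to which $\ty C_k$ can deform are $\ty A_j$ and $\ty C_j$ with $j<k$. For $\ty F_4$ they are $\ty A_2$ and $\ty C_3$. In each case $\ell$ drops.
\end{proof}

\begin{definition}\label{def:wonderful}
Let $\cG_w$ be the set of bad subsystems with $\lct(\Psi)<w$. Let $\fa_w$ be the closure of the graph of the rational map
\[ \fa\dashrightarrow\prod_{\Psi\in\cG_w}\P(\fa_\Psi).\]
Equivalently, $\fa_w$ is the blow-up of the product of the ideals of the flats $\fa\cap\Psi^\perp$. The group $W$ permutes $\cG_w$, and we set $V_w=\fa_w/W$.
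\end{definition}

By Lemma~\ref{lem:monotone}, the maximal members of $\cG_w$ that vanish at $v$ are components of $\Phi_v$. So their flats meet transversally. This means that the flats form a building set. Hence $\fa_w$ is a wonderful model: it is smooth, and it is obtained by blowing up the flats in order of increasing dimension \cite{DCP,Li}.

\section{Bad points of stable families}\label{sec:bad}

Throughout this section, $(\cY,a\cB)\to S$ is a stable family of surface pairs over a normal variety, $\cB$ is $\Q$-Cartier, and $1/2<a<1$. In particular, every $B_s$ is reduced.

\begin{definition}\label{def:simple}
The family is \emph{simple} if the following hold.
\begin{enumerate}
\item For $s$ in a dense open set $S^\circ$, the surface $Y_s$ is klt, the pair $(Y_s,B_s)$ is lc, and $K_{Y_s}+B_s$ is ample.
\item Near each bad point of a fiber, $(\cY,\cB)$ is a pull-back of \eqref{eq:model}, or it is the quotient by $(x,y,u)\mapsto(-x,-y,-u)$ of a pull-back of the invariant subfamily of \eqref{eq:model} in type $\ty C_{2k}$.
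\end{enumerate}
\end{definition}
In the quotient case, $\Phi$, $\fa$, and $\cG_w$ always refer to the model $\ty C_{2k}$.

\begin{lemma}\label{lem:klt}
The surface $Y_s$ is klt at every bad point $q$.
\end{lemma}
\begin{proof}
Let $(Y',B',q')$ be the index one cover of $Y_s$ at $q$. It is Gorenstein and slc. The point $q'$ is not an lc center of $Y'$, since the $\Q$-Cartier divisor $B'$ contains it. By \cite[Theorem 4.21]{KSB}, either $Y'$ is canonical, or it has a normal crossing or a pinch point at $q'$. In the latter two cases, the normalization and the conductor curve on it are smooth. By adjunction, the local intersection number of $B'$ with the conductor is at most $1/a<2$. So they are transverse, and $(Y',B')$ is slc. This is a contradiction.
\end{proof}

\begin{proposition}\label{prop:simple}
The family in Theorem~\ref{thm:general} is simple.
\end{proposition}
\begin{proof}
Let $q\in Y_s$ be bad. Let $(\cY',\cB')$ be the index one cover for $K_{\cY/S}$ near $q$, and let $d$ be its degree. Its formation commutes with base change \cite{Kol23}. By Lemma~\ref{lem:klt}, $\cY'\to S$ is a smoothing of a Du Val or smooth germ $Y'$.

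We claim that $\cB'$ is Cartier. Work in a Milnor tube over a small contractible neighborhood of $s$, and let $\cY^\circ$ be the smooth locus of $\cY'\to S$. We may assume that $\cY^\circ\to S$ has a section. The Milnor fiber is simply connected. So the fundamental group of the union of the smooth fibers is generated by loops in the section. This group surjects onto $\pi_1(\cY^\circ)$ by normality, and therefore $\pi_1(\cY^\circ)=1$. On $\cY^\circ$, the divisor $\cB'$ is Cartier by the Ramanujam--Samuel theorem. Hence an equation of a Cartier multiple $m\cB'$ has an $m$-th root $u$ on $\cY^\circ$. It extends to $\cY'$ by normality, which proves the claim.

The pair $(Y',\frac12B')$ is klt. So the double cover $z^2=u$ of $Y'$ is Du Val, and it has embedding dimension at most $3$. If $Y'$ is singular, this forces $u\notin\mathfrak m_{Y'}^2$. In either case, we can embed $\cY'$ in $\C^3\times S$ with $u$ as a coordinate. By Lemma~\ref{lem:arnold}, $(\cY',\cB')$ is a pull-back of \eqref{eq:model}.

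Suppose $d>1$. By \cite[Proposition 3.10]{KSB}, $Y'$ is $\xi\eta=\chi^{jd}$, and $\mu_d$ acts with weights $(1,-1,e)$, where $e$ is prime to $d$. So either $d=3$ and the type is $\ty F_4$, or $d=2$ and the type is $\ty C_k$. Choose $u$ to be an eigenfunction. If $d=3$, the linear part of $u$ cannot involve both $\xi$ and $\eta$. Then $\xi\eta$ has rank $0$ or $2$ on its kernel, whereas $\ty F_4$ requires rank $1$. If $d=2$, the group acts by $-1$. The reduction to normal form and the classifying map can be taken equivariant. So $k$ is even, and we are in the quotient case of Definition~\ref{def:simple}.
\end{proof}

\section{Degenerations and stable models}\label{sec:arcs}

\subsection{Arcs}
An \emph{arc} in a variety $S$ is a morphism from a pointed smooth curve $(\Delta,0)$ that sends $\Delta\setminus0$ to a chosen dense open set $S^\circ$. Its \emph{center} is the image of $0$. We freely shrink $\Delta$ and make ramified base changes, and $t$ denotes a parameter at $0$.

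Given two invariants $P$ and $Q$ of arcs, we say that $P$ \emph{almost determines} $Q$ if $Q$ takes at most countably many values on the arcs with any given value of $P$. This relation is transitive.

\begin{lemma}\label{lem:compare}
Let $U_1$ and $U_2$ be normal projective modifications of an analytic neighborhood of $s\in S$. Suppose that, for arcs with center $s$, the limit in $U_1$ almost determines the limit in $U_2$. Then $U_1\dashrightarrow U_2$ is a morphism over a neighborhood of $s$.
\end{lemma}
\begin{proof}
Let $U_{12}$ be the graph. Each of its points over $s$ is the limit of an analytic arc. Near $s$, the graph is the blow-up of an ideal, so this limit depends only on a finite jet of the arc. Lifting to a resolution of $S$ and approximating, we may take the arc to be algebraic. So the fibers of $U_{12}\to U_1$ above $s$ are countable, and hence finite. By properness, the map is finite over a neighborhood of $s$. It is then an isomorphism, because $U_1$ is normal.
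\end{proof}

Now fix a simple family $(\cY,a\cB)\to S$. For an arc and for $a\le w\le1$, let $P(w)$ be the isomorphism class of its stable limit of weight $w$.

Fix $s\in S$. For each bad point $q_i$ of $Y_s$, choose an $N$ as in \S\ref{subsec:periods}, and let $\Phi_i$ and $\fa_i$ be the resulting data. Let $\cG_w$ now be the disjoint union over $i$ of the sets in Definition~\ref{def:wonderful}. After a base change, an arc with center $s$ lifts to $v(t)\in\prod\fa_i$. We regard this lift, which is a finite choice, as part of the arc. Since the general fiber has no bad points, $v(t)$ has a limit
\[ [v]_\Psi\in\P(\fa_\Psi) \]
for each bad subsystem $\Psi$.

\begin{proposition}\label{prop:arcs}
Let $a\le w\le 1$.
\begin{enumerate}
\item $P(w)$ almost determines $P(a)$.
\item For arcs with center $s$, the invariants $P(w)$ and $([v]_\Psi)_{\Psi\in\cG_w}$ almost determine each other.
\end{enumerate}
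\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:general}, assuming Proposition~\ref{prop:arcs}]
Part (1) follows from Proposition~\ref{prop:simple}. Take $N=2$ at every bad point. The limit of an arc in $\prod V_{i,w}$ is the orbit of $([v]_\Psi)_{\Psi\in\cG_w}$ under a finite group. Its limit in $S_w$ is $(s,P(w))$, up to a finite choice. Now apply Lemma~\ref{lem:compare} in both directions.
\end{proof}

The remainder of this section proves Proposition~\ref{prop:arcs}. From here on, $(\cY,\cB)$ denotes a simple family over $\Delta$.

\subsection{Tails}
Let $q\in Y_0$ be a bad point with threshold $b$. Write its classifying arc as $t^kv_1(t)\in\fa$ with $v_1(0)\ne0$. After a base change, $k$ is sufficiently divisible.

\begin{lemma}\label{lem:tail}
There is a projective birational morphism $\cY^+\to\cY$, which is an isomorphism away from $q$, with the following properties.
\begin{enumerate}
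\item It is crepant for $K_\cY+b\cB$, and the strict transform $\cB^+$ is $\Q$-Cartier and relatively ample.
\item The central fiber is reduced and has one new component $T$, the \emph{tail}. It meets the rest in a rational curve $E$ with no bad points. The different of weight $b$ on $E$ is supported on at least three points.
\item Along $T\setminus E$, the family is the pull-back of \eqref{eq:model} by $v_1(t)$, or its quotient by $\pm1$.
\item The isomorphism class of $(T,E,\cB^+|_T)$ and the point $[v_1(0)]\in\P(\fa)$ determine each other up to finitely many choices.
\end{enumerate}
\end{lemma}
\begin{proof}
Blow up $(x,y,u,t)$ with weights $(k\wt x,k\wt y,k\wt u,1)$. In the quotient case, do this on the cover and divide by $\pm1$, which still acts freely in codimension $1$. The result is the blow-up of an ideal cosupported at $q$, so it is algebraic.

The weighted blow-up is the quotient by $\C^*$ of the hypersurface
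\[ f(x',y',u')+\sum t'^{\,k\wt\lambda_i}\,\lambda_i\bigl(v_1(\eta t')\bigr)\,m_i(x',y',u')=0,\qquad (x',y',u',t')\ne0. \]
Here $t=\eta t'$ and $T=\{\eta=0\}$. The chart $t'=1$ gives (3). The log discrepancy of $T$ for $(\cY,b\cB+Y_0)$ is
\[k\bigl(\wt x+\wt y+(1-b)\wt u-\wt f\bigr)=0.\]
Also, $\cB^+$ is the pull-back of $\cB$ minus $k\wt u\cdot T$. This gives (1).

Both $Y$ and $B$ are smooth away from the origin. So along $\{\eta=t'=0\}$ the hypersurface is smooth, and $\{\eta t'u'=0\}$ has normal crossings on it. Thus $(\cY^+,\cB^++Y_0^+)$ is lc along $E$, and the different of weight $b<1$ on $E$ has coefficients $<1$. The different is nonzero, and by (1) its degree is $-\deg K_E$. So $E$ is rational, the degree is $2$, and (2) follows.

For (4), put $v=v_1(0)$. The equation shows that $[v]$ determines the tail. Conversely, $X_v$ is a cover of $T\setminus E$ of known degree, which is \'etale away from $\cB^+$ and the singular points. So the tail determines $X_v$ up to finitely many choices. The resolution of $X_v$ is simply connected, so its algebraic units are constant. Therefore $X_v$ determines $\omega_0$ up to a scalar. The periods of $\omega_0$ then determine $[v]$ up to the finite group $O(\Z\Phi)$.
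\end{proof}

\subsection{Flips}
The first lemma keeps the flips away from the bad points.

\begin{lemma}\label{lem:adjunction}
If a component $D$ of $B_0$ contains a bad point, then $(K_\cY+\cB)\cdot D\ge0$.
\end{lemma}
\begin{proof}
By adjunction, this number is the degree of $K_{D^\nu}$ plus an effective different \cite[\S4.1]{Kol13}. It suffices to show that the different has coefficient $\ge2$ on a branch through the bad point.

For the types in Table~\ref{tab:types}, $B$ is a Cartier divisor on a Gorenstein surface. So the coefficient is the conductor exponent of the branch in the plane curve germ $B$. This is twice the $\delta$-invariant of the branch plus its intersection number with the other branches. It is at least $2$, since $B$ is worse than a node.

In the quotient case, the curve upstairs is $x^2+y^{2k}=0$ with $k\ge2$, and both branches have exponent $k$. If $k$ is even, then $-1$ exchanges the branches, and the coefficient is $k$. If $k$ is odd, then it preserves them, and the coefficient is $(k+1)/2\ge2$.
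\end{proof}

The second lemma will show that flips carry no moduli.

\begin{lemma}\label{lem:countable}
Let $(Y,\Theta)$ be a normal lc surface pair. Only countably many divisors over $Y$ have log discrepancy $<1$. If the point $y\in Y$ is not an lc center, then only countably many divisors with center $y$ have log discrepancy $\le1$.
\end{lemma}
\begin{proof}
Take a log resolution on which the fiber over $y$ is a divisor. Suppose that a divisor is centered at a point of the resolution which is not a node of the total boundary. Its log discrepancy is at least $2-\theta$, where $\theta\le1$ is the coefficient of the crepant boundary at that point. Over $y$ we have $\theta<1$. So, by induction, the divisors in question lie on the resolution or are obtained by repeatedly blowing up nodes.
\end{proof}

\subsection{Raising the weight}
\begin{proof}[Proof of Proposition~\ref{prop:arcs}]
\emph{Step 1: crossing one wall.}
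Let $(\cY^-,\cB^-)$ be a simple family over $\Delta$, stable for a weight $b_0<1$. Let $b\in[b_0,1]$ be the largest weight for which the central fiber is slc and $K+b\cB^-$ is relatively nef. Only components of $B_0^-$ can be negative on $\cB^-$, so $b$ is rational. The family stays stable for the weights in $[b_0,b)$. By \cite[Theorem 1.1]{HX}, $K+b\cB^-$ is relatively semiample. It defines a morphism $\cY^-\to\cY^b$ to the stable model of weight $b$. A contracted curve $D$ has $\cB^-\cdot D<0$, so it is a component of $B_0^-$. If $b=1$, we stop here.

Let $b<1$. Then $(K+\cB^-)\cdot D<0$, so $D$ contains no bad point by Lemma~\ref{lem:adjunction}. Thus $(\cY^-,\cB^-+Y_0^-)$ is lc near the contracted curves. They lie in the $\Q$-Cartier divisor $\cB^-$. So at weight $b$, every divisor centered in them has positive log discrepancy. In particular, on the normalization of $Y_0^b$, the points over their images are not lc centers.

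Let $\cY'\to\cY^b$ be the $(K+\cB^-)$-flip. It exists by \cite{BCHM}, since near the contracted curves it is a klt flip for a weight slightly larger than $b$. The divisor $\cB'$ is $\Q$-Cartier and relatively ample. By \cite[Lemma 3.38]{KM}, the pair $(\cY',\cB'+Y_0')$ is lc near the flipped curves and has no lc center inside them. So the flipped curves contain no bad points, and they are neither double curves nor components of $B_0'$.

Finally, apply Lemma~\ref{lem:tail} at all bad points with threshold $b$, and call the result $\cY^+$. By Lemma~\ref{lem:monotone}, the bad points on the new tails have thresholds $>b$. So $\cY^+$ is a simple family, stable for weights slightly larger than $b$.

Starting from weight $a$, this process ends after finitely many steps. Indeed, only finitely many tails are created, because the root systems on a tail are proper subsystems of the one that produced it. A step that creates no tail lowers the number of components of $B_0$.

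\smallskip
\emph{Step 2: comparing the central fibers.}
We consider central fibers together with their divisors. The number of steps and the walls $b$ range over a countable set, so we may fix them. Recall that a demi-normal surface is determined by its normalization, its conductor, and its gluing involution \cite[Proposition 5.3]{Kol13}. Also, a normal proper birational model over a normal surface is determined by its exceptional divisors.

(i) \emph{Each of $Y_0^\pm$ determines $Y_0^b$.} The maps $Y_0^\pm\to Y_0^b$ have connected fibers and a seminormal target. So $Y_0^b$ is the $\operatorname{Proj}$ of the section ring of $K+bB_0^\pm$.

(ii) \emph{$Y_0^b$ almost determines $Y_0^-$.} The map between them contracts no component and no double curve. Its exceptional curves have log discrepancy $1-b<1$. Apply Lemma~\ref{lem:countable}.

(iii) \emph{$Y_0^-$ and the new tails almost determine $Y_0^+$.} The normalization of $Y_0^+$ consists of the new tails and a birational model of the normalization of $Y_0^b$. This model has two kinds of exceptional curves. The curves $E$ have log discrepancy $0$. The flipped curves have log discrepancy $1$, and they lie over points that are determined by $Y_0^-$ and are not lc centers. So Lemma~\ref{lem:countable} leaves countably many models. The gluing of the old double curves is inherited from $Y_0^b$. The gluing along each $E$ must match the differents, so by Lemma~\ref{lem:tail}(2) there are finitely many choices for it.

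(iv) \emph{$Y_0^+$ almost determines the new tails}, since they are among its components.

By (i) and (ii), $P(w)$ almost determines the limits of all smaller weights. This proves (1). Adding (iii) and (iv), we see the following for arcs with center $s$: the limit $P(w)$ and the list of the tails created at weights $<w$ almost determine each other.

\smallskip
\emph{Step 3: identifying the tails.}
We claim that every bad point that appears is labelled by a bad subsystem $\Psi$, in such a way that its classifying arc $v'(t)\in\fa_\Psi$ satisfies
\begin{equation}\label{eq:label}
\alpha(v'(t))=t^{-j}u_\alpha(t)\,\alpha(v(t))\qquad(\alpha\in\Psi),
\end{equation}
with $j$ and $u_\alpha(0)\ne0$ independent of $\alpha$. In the quotient case, we label the points on the cover. The claim is clear for the $q_i$. Suppose that it holds for a point, and write $v'=t^kv_1$ with $v_1(0)\neq0$. By Lemma~\ref{lem:tail}(3), the bad points on its tail correspond to the bad components of $\Psi_{v_1(0)}$. At such a point, the form $\omega_0$ of the model of $\Psi$ generates the relative dualizing sheaf of the cyclic cover, and it has the periods $\alpha(v_1(t))$. So Lemma~\ref{lem:unit} gives \eqref{eq:label} there too.

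By \eqref{eq:label}, $[v_1(0)]=[v]_\Psi$. Let $\mathcal T\subset\cG_w$ be the set of labels of the tails created at weights $<w$. There are finitely many possibilities for $\mathcal T$, so we may fix it. By Lemma~\ref{lem:tail}(4), these tails and $([v]_\Psi)_{\Psi\in\mathcal T}$ almost determine each other.

It remains to recover $[v]_\Psi$ for an arbitrary $\Psi\in\cG_w$. By Lemma~\ref{lem:monotone}, the $\Phi_i$ containing $\Psi$ belongs to $\mathcal T$. Let $\Psi'$ be a minimal member of $\mathcal T$ containing $\Psi$. Suppose that $[v]_{\Psi'}$ vanishes on $\Psi$. Then, by the same lemma, $\Psi$ lies in the label of a bad point with threshold $<w$ on the tail of $\Psi'$. This contradicts minimality. So $[v]_\Psi$ is the restriction of $[v]_{\Psi'}$, and (2) follows.
\end{proof}

\section{K3 surfaces with a nonsymplectic automorphism}\label{sec:k3}

\subsection{The family of small weight}
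We use the following from \cite[\S\S3--4]{AEH}. The space $\oF_\rho(\epsilon)$ parametrizes slc pairs $(X,\epsilon R)$ in which $\omega_X$ is trivial and $R$ is an ample Cartier divisor. It is semi-toroidal. In particular, $\oF_\Gamma$ dominates the Baily--Borel compactification of $\D/\Gamma$, and it is dominated by a toroidal one.

The group $\Gamma$ is neat, and a dense open subset of $\D/\Gamma$ carries a family of our K3 surfaces with monodromy $\Gamma$. Choose a finite surjection $S\to\oF_\Gamma$ from a normal variety over which this family extends to a stable family $(\cX,\epsilon\cR)$. The automorphism $\sigma$ extends to $\cX$, because the automorphism scheme is finite over $S$. It acts trivially on $\cR$.

On the general fiber, $R$ is the only curve fixed by a nontrivial power of $\sigma$. Indeed, any other such curve would be disjoint from the ample divisor $R$. Let $(\cY,\cB)=(\cX,\cR)/\sigma$. Then $K_{\cX/S}+c\cR$ is the pull-back of $K_{\cY/S}+w\cB$, where
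\[ w=1-\frac{1-c}N>\frac12 .\]
So $(\cY,a\cB)$ is a stable family for the weight $a$ that corresponds to $\epsilon$, and $\cB$ is $\Q$-Cartier. We call a point of $R_s$ bad if its image is bad.

\begin{lemma}\label{lem:k3simple}
Near a Du Val singular point of $X_s$ lying on $R_s$, we have $\cX=\{f_s(x,y,z^N)=0\}$ and $\cR=\{z=0\}$, and $\sigma$ multiplies $z$ by $\zeta$. Every bad point is of this form. Hence $(\cY,\cB)$ is simple, and near a bad point $\cX$ is the $N$-fold cover of \S\ref{subsec:periods}.
\end{lemma}
\begin{proof}
The tangent space of $X_s$ has dimension $3$. That of the Cartier divisor $R_s$ has dimension at least $2$, and $\sigma$ acts trivially on it. So we can embed $\cX$ equivariantly in $\C^3\times S$, with $\sigma$ fixing $x$ and $y$ and scaling $z$. Choose an equation that is an eigenfunction. It is not divisible by $z$, so it is invariant. The action on the $2$-form shows that $\sigma$ multiplies $z$ by $\zeta$. The fixed locus $\{z=0\}$ is a flat family of curves, so it equals $\cR$.

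At a bad point, $Y_s$ is klt by Lemma~\ref{lem:klt}, and $(Y_s,aB_s)$ is lc. So $(Y_s,(1-\frac1N)B_s)$ is klt, and $X_s$ is Du Val. It is singular there, since otherwise $\sigma$ would be a reflection, and $Y_s$ and $B_s$ would be smooth.
\end{proof}

\subsection{Special root systems}
Let $s\in S$ lie over the image of $x\in\D$. Then $X_s$ is the K3 surface with Du Val singularities that has period $x$ and ample class $[R]$. Its singular points correspond to the components of $\Phi_x$, which are their systems of vanishing roots.

\begin{lemma}\label{lem:special}
A component $\Phi$ of $\Phi_x$ is special if and only if the corresponding point $q$ is bad. In this case $\Phi$ occurs in Table~\ref{tab:walls}, and $c(\Phi)<c$ if and only if $\lct(\Phi)<w$.
\end{lemma}
\begin{proof}
Either condition implies that $\sigma$ fixes $q$. Take an invariant Milnor ball around $q$, and let $M$ be its preimage in the minimal resolution of a general nearby fiber. Then $H_2(M)=\Z\Phi$, and the Lefschetz formula gives
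\[\chi(M^\sigma)=1+\tr(\rho\mid\Z\Phi).\]
If $q\notin R_s$, then $M^\sigma$ is a disjoint union of points and smooth rational curves. So the trace is at least $-1$. If $q\in R_s$, then the trace is $-\mu(R_s,q)$, by Lemma~\ref{lem:k3simple} and \eqref{eq:trace}. This is at most $-2$ exactly when $q$ is bad. The rest follows from Lemma~\ref{lem:arnold}.
\end{proof}

\subsection{Period coordinates at the boundary}
Now let $x\in\oF_\Gamma$ be any point, and let $s\in S$ lie over it. A marking of a general nearby fiber places the root systems $\Phi_1,\dots,\Phi_m$ of the bad points of $X_s$ inside $L$. Using the bilinear form, we identify $\fa=\prod\fa_i$ with the $\zeta$-eigenspace of $\bigoplus\C\Phi_i\subset L_\C$.

\begin{proposition}\label{prop:product}
There is an isomorphism of germs $(\oF_\Gamma,x)\simeq U_0\times(\fa,0)$, with second projection $p$, that has the following properties.
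\begin{enumerate}
\item The boundary of $\oF_\Gamma$ is pulled back from $U_0$.
\item For $\alpha\in\Phi_i$, the function $\alpha(p)$ vanishes at an interior point if and only if its period is orthogonal to $\alpha$.
\item The classifying map lifts to $v\colon(S,s)\to(\fa,0)$. On $S$, we have $\alpha(p)=u_\alpha\cdot\alpha(v)$, where $u_\alpha(s)$ is nonzero and is the same for all $\alpha\in\Phi_i$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $U$ be a small neighborhood of $x$, and put $U^\circ=U\cap\D/\Gamma$. The marking selects a component of the preimage of $U^\circ$ in $\D$. Let $\Gamma_x\subset\Gamma$ be its stabilizer. The local monodromy group at $s$ has finite index in $\Gamma_x$, and it preserves the finite sets $\Phi_i$. So each element of $\Gamma_x$ has a power that fixes $\Phi_i$ pointwise. Since $\Gamma$ is neat, $\Gamma_x$ itself fixes $\Phi_i$ pointwise. In particular, the lift $v$ exists.

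We choose a vector $e\in L_\C$ as follows. If $x$ is an interior point with period $\omega_x$, put $e=\overline\omega_x$. Otherwise, $x$ lies over a Baily--Borel cusp, given by an isotropic sublattice $J\subset T_\rho$ that is $\rho$-invariant. The group $\Gamma_x$ acts on $J$ through a finite group, and hence trivially. Let $e$ be the $\overline\zeta$-eigencomponent of a nonzero vector $e_0\in J$. If $\cN$ is the logarithm of the monodromy of an arc with center $s$, then $J\subset\operatorname{im}\cN$ and $\Phi_i\subset\ker\cN$. So $J\perp\Phi_i$. In both cases, $e$ is an isotropic $\overline\zeta$-eigenvector, fixed by $\Gamma_x$ and orthogonal to the $\Phi_i$. Moreover, $(\omega,e)\ne0$ for the periods $\omega$ over $U^\circ$. Define $p\colon U^\circ\to\fa$ by
\[ \alpha(p)=\frac{(\omega,\alpha)}{(\omega,e)} .\]
Then (2) holds.

Let $\Omega$ generate $\omega_{\cX/S}$ over a neighborhood of $s$. We claim that $(\Omega,e)$ is a unit at $s$. This is clear in the interior. At the boundary, $(\Omega,e)=(\Omega,e_0)$ is single valued and has moderate growth, so it is meromorphic. Along an arc with center $s$, the form $\Omega$ generates the dualizing sheaf of a Kulikov model. So its limit spans $F^2$ of the limit mixed Hodge structure. The lattice $J$ spans the lowest step of the weight filtration, which is dual to the highest graded piece. In Type III, $F^2$ spans that piece. In Type II, it spans a non-real line in that piece, which has rank $2$. In both cases, $(\Omega,e_0)$ has a finite nonzero limit. As $S$ is normal, the claim follows.

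Now Lemma~\ref{lem:unit} gives (3). In particular, $p$ is bounded near $x$. So it extends holomorphically to $U$, with $p(x)=0$.

For $\xi\in\fa$, consider the infinitesimal Eichler transvection
\[ A_\xi(y)=(y,e)\,\xi-(y,\xi)\,e .\]
The endomorphisms $A_\xi$ of $L_\C$ are skew. They commute with $\rho$, with $\Gamma_x$, and with each other. So they define commuting holomorphic vector fields $\partial_\xi$ on $U^\circ$. We have $(A_\xi\omega,e)=0$ and $(A_\xi\omega,\alpha)=(\omega,e)(\xi,\alpha)$. Therefore
\[ \partial_\xi\,p=\xi .\]

Let $U^{\rm tor}$ be the preimage of $U$ in a toroidal compactification. Near a general point of a boundary divisor, it is obtained by adding the zero section to the $\C^*$-bundle $\exp(\C\cN)\D/\exp(\Z\cN)$. Here $\exp\cN\in\Gamma_x$ is the monodromy around the divisor. Since $A_\xi$ commutes with $\cN$, the field $\partial_\xi$ is $\C^*$-invariant. So it extends across the zero section, and it is tangent to it. By normality, $\partial_\xi$ extends to $U^{\rm tor}$ and descends to $U$. Its flow preserves the boundary of $U^{\rm tor}$, which is a divisor, and hence also the boundary of $U$.

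Put $U_0=p^{-1}(0)$. The map $(y,\xi)\mapsto\exp(\partial_\xi)y$ is the required isomorphism of germs. Its inverse is $y\mapsto(\exp(-\partial_{p(y)})y,\,p(y))$.
\end{proof}

\subsection{The compactification of weight $c$}
\begin{proof}[Proof of Theorem~\ref{thm:k3}]
We may assume that $\epsilon<c$. Keep the notation above. We claim that the branches at $x$ of the $Z_\Phi$ with $c(\Phi)<c$ are exactly the subspaces
\[ U_0\times(\fa\cap\Psi^\perp),\qquad \Psi\in\cG_w .\]

Such a subspace is reduced and irreducible, because $U_0$ is normal. It meets the interior by Proposition~\ref{prop:product}(1). By part (3), the surface over its general point has a bad point with root system $\Psi$. So $\Psi$ is special by Lemma~\ref{lem:special}, and by part (2) the subspace is a branch of $Z_\Psi$.

Conversely, take a general point of a branch of $Z_\Phi$, close to $x$. Near this point, the branch is cut out by a $\Gamma$-translate $\Psi$ of $\Phi$. By Lemma~\ref{lem:special}, $\Psi$ is the root system of a bad point. The bad points form a closed subset of $\cX$, so this one is close to a bad point of $X_s$. Hence $\Psi$ is a bad subsystem of some $\Phi_i$, and the claim follows.

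Two distinct roots of $\bigcup\Phi_i$ are not congruent modulo $nL$, because their difference has square between $-8$ and $-2$. So distinct members of $\cG_w$ are not $\Gamma$-equivalent, and each $Z_\Phi$ has at most one branch at $x$. Thus, near $x$, the blow-up $\mathcal W\to\oF_\Gamma$ in the statement is
\[ U_0\times\prod\fa_{i,w}\longrightarrow U_0\times\prod\fa_i .\]
This proves the second assertion, and it shows that $\mathcal W$ is normal. By Proposition~\ref{prop:product}(3), an arc in $S$ with center $s$ has the limit $(x,([v]_\Psi)_{\Psi\in\cG_w})$ in $\mathcal W$.

It remains to compare $\mathcal W$ with $\oF_\Gamma(c)$. Every arc in $\oF_\Gamma$ lifts to $S$ after a base change. The automorphism $\sigma$ acts on its stable model of weight $c$, and the quotient is the stable model of weight $w$.

The two central fibers $X_0$ and $Y_0$ almost determine each other. In one direction, this holds because the stable pair $X_0$ has finitely many automorphisms. In the other, the normalization of $X_0$ is a crepant cover of degree $N$ of the normalization of $Y_0$. So it is \'etale away from $B_0$, the conductor, and the singular points. Its conductor and its gluing involution lift those of $Y_0$. This leaves finitely many possibilities.

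Hence the limit in $\oF_\Gamma(c)$ and $P(w)$ almost determine each other. The same holds for $x$ and $P(a)$. By Proposition~\ref{prop:arcs}(1) and Lemma~\ref{lem:compare}, the birational map $\oF_\Gamma(c)\dashrightarrow\oF_\Gamma$ is a morphism. By Proposition~\ref{prop:arcs}(2) and the same lemma, $\oF_\Gamma(c)\simeq\mathcal W$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:walls}]
Every special $\Phi$ has $r(\Phi)\ge2$. So, by the local description, it contributes a new exceptional divisor when $c$ passes $c(\Phi)$. This proves the first statement.

For the second, let $(\cX,\cR)$ be the stable model of weight $1$ of an arc. It is plt, so $\cR$ is normal. By adjunction, $\cR\to\Delta$ is a family of stable curves. So the limit in $\oF_\Gamma(1)$ determines the limit in $\overline M_g$, and Lemma~\ref{lem:compare} applies.
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{K3 surfaces of degree 2}
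Here $N=2$, the quotient pairs are plane sextics, and $\oF_\rho(\epsilon)$ is the compactification of \cite{AET}.

\begin{corollary}
For K3 surfaces of degree $2$ there are exactly $26$ walls. They are the numbers $c=2/h$, where $3\le h\le20$, or $h$ is even and $22\le h\le36$.
\end{corollary}
\begin{proof}
The involution $\rho$ acts by $-1$ on $[R]^\perp$. So every component of $\Phi_x$ of rank at least $2$ is special, and $c(\Phi)=2/h$, where $h$ is its Coxeter number. The rank is at most $19$. There are sextics with an $A_{19}$ point and with a $D_{19}$ point \cite{Deg}. By Proposition~\ref{prop:product}, all their connected subdiagrams also occur. The Coxeter numbers $12$, $18$, and $30$ of type $E$ are already in the list.
\end{proof}

\subsection{Automorphisms of higher order}
Let $N=3$. One passes from $\oF_\Gamma$ to $\oF_\Gamma(1)$ by blowing up the $Z_\Phi$ of codimension $4$ at $c=1/10$, then those of codimension $3$ at $c=1/4$, and then those of codimension $2$ at $c=1/2$. Together with the semifans of \cite{ADH}, this describes the four maximal families in all weights. The entry $E_7$ of Table~\ref{tab:walls} is needed. In genus $4$, it comes from a canonical curve with a cusp at the vertex of its quadric cone.

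For $N=4$ and $N=5$, the only possible wall has $w=5/6$, and for $N\ge6$ there is none. For the quadruple covers of $\P^2$, the wall separates Hacking's space of quartics from Hassett's space, which is $\overline M_3$ \cite{Hac,Has99}.

\subsection{Plane quintics}
Hacking's space of quintics has weight $3/5+\epsilon$, so Theorem~\ref{thm:general} applies to it directly. It gives the normalized compactifications of all larger weights as modifications of this space. The walls are among the numbers $\frac12+\frac1\ell$ with $3\le\ell\le9$.

\begin{thebibliography}{BCHM10}
\bibitem[ADH24]{ADH} V. Alexeev, A. Deopurkar, C. Han, \emph{Compactifications of moduli spaces of K3 surfaces with a higher-order nonsymplectic automorphism}, arXiv preprint, 2024.
\bibitem[AE22]{AE22} V. Alexeev, P. Engel, \emph{Compactifications of moduli spaces of K3 surfaces with a nonsymplectic involution}, arXiv:2208.10383.
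\bibitem[AE23]{AE23} V. Alexeev, P. Engel, \emph{Compact moduli of K3 surfaces}, Ann. of Math. 198 (2023).
\bibitem[AEH24]{AEH} V. Alexeev, P. Engel, C. Han, \emph{Compact moduli of K3 surfaces with a nonsymplectic automorphism}, Trans. Amer. Math. Soc. Ser. B 11 (2024).
\bibitem[AET23]{AET} V. Alexeev, P. Engel, A. Thompson, \emph{Stable pair compactification of moduli of K3 surfaces of degree 2}, J. Reine Angew. Math. 799 (2023).
\bibitem[Arn78]{Arn} V. I. Arnold, \emph{Critical points of functions on a manifold with boundary, the simple Lie groups $B_k$, $C_k$, $F_4$ and singularities of evolutes}, Russian Math. Surveys 33 (1978).
\bibitem[ABIP23]{ABIP} K. Ascher, D. Bejleri, G. Inchiostro, Zs. Patakfalvi, \emph{Wall crossing for moduli of stable log pairs}, Ann. of Math. 198 (2023).
\bibitem[BCHM10]{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).
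\bibitem[Bri71]{Bri} E. Brieskorn, \emph{Singular elements of semi-simple algebraic groups}, Actes du Congr\`es International des Math\'ematiciens (Nice, 1970), vol. 2, 1971.
\bibitem[CML13]{CML} S. Casalaina-Martin, R. Laza, \emph{Simultaneous semi-stable reduction for curves with ADE singularities}, Trans. Amer. Math. Soc. 365 (2013).
\bibitem[DCP95]{DCP} C. De Concini, C. Procesi, \emph{Wonderful models of subspace arrangements}, Selecta Math. 1 (1995).
\bibitem[Deg08]{Deg} A. Degtyarev, \emph{On deformations of singular plane sextics}, J. Algebraic Geom. 17 (2008).
\bibitem[Fed14]{Fed} M. Fedorchuk, \emph{Moduli spaces of hyperelliptic curves with A and D singularities}, Math. Z. 276 (2014).
\bibitem[Hac04]{Hac} P. Hacking, \emph{Compact moduli of plane curves}, Duke Math. J. 124 (2004).
\bibitem[HX13]{HX} C. Hacon, C. Xu, \emph{Existence of log canonical closures}, Invent. Math. 192 (2013).
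\bibitem[Has99]{Has99} B. Hassett, \emph{Stable log surfaces and limits of quartic plane curves}, Manuscripta Math. 100 (1999).
\bibitem[Has00]{Has00} B. Hassett, \emph{Local stable reduction of plane curve singularities}, J. Reine Angew. Math. 520 (2000).
\bibitem[Has03]{Has03} B. Hassett, \emph{Moduli spaces of weighted pointed stable curves}, Adv. Math. 173 (2003).
\bibitem[Kol13]{Kol13} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Univ. Press, 2013.
\bibitem[Kol23]{Kol23} J. Koll\'ar, \emph{Families of varieties of general type}, Cambridge Univ. Press, 2023.
\bibitem[KM98]{KM} J. Koll\'ar, S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.
\bibitem[KSB88]{KSB} J. Koll\'ar, N. Shepherd-Barron, \emph{Threefolds and deformations of surface singularities}, Invent. Math. 91 (1988).
\bibitem[Li09]{Li} L. Li, \emph{Wonderful compactification of an arrangement of subvarieties}, Michigan Math. J. 58 (2009).
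\bibitem[Loo75]{Loo} E. Looijenga, \emph{A period mapping for certain semi-universal deformations}, Compositio Math. 30 (1975).
\bibitem[MZ23]{MZ} F. Meng, Z. Zhuang, \emph{MMP for locally stable families and wall crossing for moduli of stable pairs}, arXiv:2311.01319.
\bibitem[Pin74]{Pin} H. Pinkham, \emph{Deformations of algebraic varieties with $G_m$ action}, Ast\'erisque 20 (1974).
\bibitem[Slo80]{Slo} P. Slodowy, \emph{Simple singularities and simple algebraic groups}, Lecture Notes in Math. 815, Springer, 1980.
\end{thebibliography}
\end{document}
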